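\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{hypRL}{Hypothesis RL}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\bw}{\mathbf w}
\newcommand{\be}{\mathbf e}
\newcommand{\sz}{\mathsf z}
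\newcommand{\sT}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\sumstar}{\sideset{}{^{*}}\sum}

\begin{document}
\title[Multiple Dirichlet series and the fourth moment]{Multiple Dirichlet series beyond the 2-swap barrier and the fourth moment of real Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The multiple Dirichlet series attached to the $k$th moment of real Dirichlet $L$-functions is known to continue to a polyhedral tube domain. For $k\geq4$, certain faces of this domain block access to the 2-swap terms. We continue the series across all of these faces, assuming the Ramanujan conjecture for $\GL_2$ and the Lindel\"of hypothesis for symmetric square and symmetric fourth power $L$-functions.

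Under the same assumptions, we deduce an asymptotic formula for the shifted fourth moment, with all sixteen terms predicted by Conrey, Farmer, Keating, Rubinstein and Snaith and with a power-saving error term.
\end{abstract}
\maketitle

\section{Introduction and statement of results}
Let $f$ be a smooth function of compact support in $(0,\infty)$. We study the moments
\[
\mathcal M(X)=\sumstar_{d\geq1}f(d/X)\,L(s_1,\chi_{8d})\cdots L(s_k,\chi_{8d}),
\]
where the star restricts $d$ to odd square-free integers. Put
\[
\mathcal X(s)=\Big(\frac\pi8\Big)^{s-1/2}\frac{\Gamma(\frac{1-s}2)}{\Gamma(\frac s2)},\qquad
T(s_1,\dots,s_k)=\frac2{3\zeta(2)}\sum_{\substack{n_1\cdots n_k=\square\\ n_1\cdots n_k\text{ odd}}}\frac{\prod_{p\mid n_1\cdots n_k}(1+1/p)^{-1}}{n_1^{s_1}\cdots n_k^{s_k}}.
\]
The function $T$ continues meromorphically to $\re(s_j)>1/4$. For $J\subset\{1,\dots,k\}$, let $w_J=1+|J|/2-\sum_{j\in J}s_j$, and let $s_j^J$ be $1-s_j$ for $j\in J$ and $s_j$ otherwise. The recipe of \cite{CFKRS} makes the following prediction.

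\begin{conjecture}[Conrey, Farmer, Keating, Rubinstein, Snaith]\label{con:cfkrs}
If the $s_j$ are close to the critical line, then
\begin{equation}\label{eq:recipe}
\mathcal M(X)=\sum_{J\subset\{1,\dots,k\}}X^{w_J}\tilde f(w_J)\,T(s_1^J,\dots,s_k^J)\prod_{j\in J}\mathcal X(s_j)+\mathcal E(X),
\end{equation}
where $\tilde f$ is the Mellin transform of $f$ and $\mathcal E(X)\ll X^{1-\delta}$ for some $\delta>0$.
\end{conjecture}

When some of the $w_J$ coincide, the sum is interpreted by continuity. A term with $|J|=\ell$ is called an $\ell$-swap term.

Power-saving error terms are known for $k\le3$, by work of Jutila \cite{Jut} and Soundararajan \cite{Sou}; see also \cite{DGH,DiWh}. For $k=4$, the main term at the central point is $X$ times a polynomial of degree $10$ in $\log X$. Shen \cite{She} found its leading term under the generalized Riemann hypothesis. Building on work of Li \cite{Li}, Shen and Stucky \cite{ShSt} proved unconditionally that $\mathcal E(X)\ll X(\log X)^{6+\epsilon}$. Over function fields, Diaconu, Pa\c sol and Popa \cite{DPP} obtained a power saving for a weighted fourth moment. For general $k$, the $0$- and $1$-swap terms can be detected under the Lindel\"of hypothesis \cite{CoRo,Cec}.

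By Mellin inversion,
\begin{equation}\label{eq:perron}
\mathcal M(X)=\frac1{2\pi i}\int_{(2)}A(s_1,\dots,s_k,w)\tilde f(w)X^w\,dw,
\end{equation}
where
\[
A(s_1,\dots,s_k,w)=\sumstar_{d\ge1}\frac{L(s_1,\chi_{8d})\cdots L(s_k,\chi_{8d})}{d^w}.
\]
Let $\mathcal R_k$ be the tube domain defined by the inequalities
\begin{equation}\label{eq:region}
\re(s_{i_1}+\dots+s_{i_t}+2w)>1+3t/4\qquad(0\le t\le4,\ i_1<\dots<i_t),
\end{equation}
together with their images under the maps $(s_j,w)\mapsto(s_j^J,w+1-w_J)$. Our starting point is the main theorem of \cite{Cec}.

\begin{theorem}[\v Cech]\label{thm:cech}
Suppose that $k\le4$, or that the Lindel\"of hypothesis holds for real Dirichlet $L$-functions. Then $A\prod_J(w-w_J)$ is holomorphic in $\mathcal R_k$ and polynomially bounded in vertical strips. The residue of $A$ at $w=w_J$ is $T(s_1^J,\dots,s_k^J)\prod_{j\in J}\mathcal X(s_j)$.
\end{theorem}

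We call a facet of $\mathcal R_k$ a \emph{barrier} if it comes from an inequality with $t=4$. For $k=4$ there is one barrier, and the point $(\frac12,\frac12,\frac12,\frac12,1)$ lies in its relative interior. The barriers are identified in \cite{Cec} as the obstruction to the fourth moment and to the 2-swap terms. Iterating the known functional equations does not move them.

We cross the barriers under the following standard conjectures. Let $\pi$ be an automorphic representation of $\GL_2$ over $\Q$ which is either unitary cuspidal or induced from two unitary characters. Put $\pi_{2i}=\mathrm{Sym}^{2i}\pi\otimes\omega_\pi^{-i}$. For $i=1,2$ this is automorphic \cite{GJ,Kim}. We write $C(\cdot)$ for the analytic conductor.

\begin{hypRL}
Every such $\pi$ is tempered at all places. If $\pi'=\pi_4$, or if $\pi'=\pi_2\otimes\chi$ with $\chi^2=1$, then $L(\frac12+it,\pi')\ll_\epsilon (C(\pi')(1+|t|))^\epsilon$.
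\end{hypRL}

This contains the Lindel\"of hypothesis required in Theorem \ref{thm:cech}. Our main result is the following.

\begin{theorem}\label{thm:main}
Assume Hypothesis RL and let $k\geq4$. Then $A\prod_J(w-w_J)$ continues holomorphically to an open tube domain which contains $\mathcal R_k$ and the relative interior of every barrier. It is polynomially bounded in vertical strips in this domain.
\end{theorem}

The first corollary is the case $k=4$ of Conjecture \ref{con:cfkrs}.

\begin{corollary}\label{cor:fourth}
Assume Hypothesis RL and let $k=4$. There is a $\delta>0$ such that \eqref{eq:recipe} holds with $\mathcal E(X)\ll X^{1-\delta}$, uniformly for $|\re(s_j)-\frac12|\le\delta$ and $|\im(s_j)|\le X^\delta$. In particular,
\[
\sumstar_{d\geq1}f(d/X)\,L(\tfrac12,\chi_{8d})^4=XP_f(\log X)+O(X^{1-\delta}),
\]
where $P_f$ is the polynomial predicted by the recipe.
\end{corollary}

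The second corollary detects 2-swap terms to the right of the critical line, for every $k\ge4$.

\begin{corollary}\label{cor:swap}
Assume Hypothesis RL and let $k\ge4$. Fix $s_1,\dots,s_k$ with real parts in $(\frac12,\frac34)$, such that $\re(s_j)=\sigma$ for $j\le4$ and $\re(s_j)>\sigma$ for $j>4$. Then \eqref{eq:recipe} holds with $\mathcal E(X)\ll X^{2-2\sigma-\delta}$, for some $\delta>0$ depending on the $s_j$.
\end{corollary}

The six 2-swap terms with $J\subset\{1,2,3,4\}$ have size $X^{2-2\sigma}$. Theorem \ref{thm:cech} only gives the error $O(X^{2-2\sigma+\epsilon})$, which hides them.

\begin{remark}
Unlike Theorem \ref{thm:cech}, our result is conditional even for $k=4$, and we have not been able to remove Hypothesis RL. The saving $\delta$ is small, and we do not compute it. For $k\ge5$, the points with all $\re(s_j)$ equal lie on several barriers at once, and Theorem \ref{thm:main} does not reach them.
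\end{remark}

We now outline the proof. A product of two real Dirichlet $L$-functions is a Whittaker coefficient of an Eisenstein series on the metaplectic cover of $\mathrm{Sp}_4$ \cite{BFH}. Consider the inner products $b(m)$, $|m|\ll X$, of the Fourier--Jacobi coefficients of two such series. Up to harmless factors, $b(0)$ is $\mathcal M(X)/X$. For a smooth $V$ of mass one,
\[
R\,b(0)\approx\sum_rV(r/R)\sum_{r^2\mid m}b(m)-\sum_{m'\ne0}\sum_rV(r/R)\,b(m'r^2).
\]
Square moduli are used because the theta multiplier is trivial on them. Poisson summation in $\Z^4$ turns the first sum into an average of $R^3X^{-1}\sum_{r\approx R}\lambda(r^4)$, where $\lambda$ denotes Hecke eigenvalues on $\GL_2$. Any power of cancellation therefore suffices when $R$ is close to $X^{1/3}$. In the second sum we detect squares by quadratic characters, and the same Poisson summation leads to quadratic twists of symmetric squares. Here the Lindel\"of bound suffices as soon as $R$ exceeds $X^{1/3}$ by a small power of $X$.

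The idea of isolating the coefficient of index zero was suggested by Jiang's integral for the linear group $\mathrm{GSp}_4\times\mathrm{GSp}_4$ \cite{Jia}. The Poisson summation is a form of the Rankin--Selberg method of Kohnen and Skoruppa \cite{KS}. The identity above is a variant of the delta symbol of Duke, Friedlander and Iwaniec \cite{DFI}.

\section{Preliminaries}
\subsection{Conventions}
We assume Hypothesis RL from now on. Places of $\Q$ are denoted by $p\le\infty$, and $\psi$ is the standard character of $\A/\Q$. For a group $\mathsf G$ we put $[\mathsf G]=\mathsf G(\Q)\backslash\mathsf G(\A)$.

Let $N$ be a square-free integer divisible by all primes below $100$, and let $\Sigma$ consist of $\infty$ and the primes dividing $N$. We write $\zeta_\Sigma$, $\zeta^\Sigma$ and $\zeta_d$ for the products of the local zeta factors over $p\in\Sigma$, over $p\notin\Sigma$ and over $p\mid d$. Here $\zeta_\infty(s)=\pi^{-s/2}\Gamma(s/2)$. We put $|x|_\Sigma=\prod_{p\in\Sigma}|x|_p$.

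A parameter $\cC\geq N$ bounds the levels and Sobolev norms of all our test data. Up to the end of Section \ref{sec:estimate}, implied constants may depend on $\epsilon$ and polynomially on $\cC$. In estimates at a single prime $p\notin\Sigma$, they depend only on $\epsilon$.

\subsection{The metaplectic group}
Let $G=\mathrm{Sp}_4$ act on row vectors, preserving $\langle x,y\rangle=x_1y_4-x_4y_1+x_2y_3-x_3y_2$. Let $\mathsf N$ be the upper triangular unipotent subgroup and $K=\prod K_p$ the standard maximal compact subgroup. The metaplectic cover $\tilde G(\A)$ splits over $G(\Q)$, over unipotent subgroups, and over $K_p$ for odd $p$.

Put $\be=(0,0,0,1)$ and $a(t)=\diag(t^{-1},1,1,t)$. Let $\sz_\bw(x)$ be the transvection $y\mapsto y+x\langle y,\bw\rangle\bw$. The stabilizer of $\be$ is the Jacobi group $\cJ=\SL_2\ltimes\cH$. The center of the Heisenberg group $\cH$ consists of the elements $\sz(x)=\sz_\be(x)$. We have $a(t)\sz(x)=\sz(x/t^2)a(t)$, and $dg=|t|^4dj\,d^\times t\,dk$ for $g=ja(t)k$. For $\gamma\in G(\Q_p)$, let $q(\gamma)$ be the largest absolute value of a minor of $\gamma$.

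Let $p\notin\Sigma$. The lattices $\cP_\gamma=\Z_p^4\cap\Z_p^4\gamma^{-1}$ and $\cP_\gamma^*=\Z_p^4+\Z_p^4\gamma^{-1}$ are dual to each other, and the second has volume $q(\gamma)$. Let $\omega$ be the Schr\"odinger--Weil representation on $\mathcal S(\Q_p^2)$. We normalize it so that $\sz(x)$ and the vector $\tau\be$ act by multiplication by $\psi(xy_1^2)$ and $\psi(2\tau y_1)$. Let $\varphi_0$ be the indicator function of $\Z_p^2$. The Cartan decomposition gives
\begin{equation}\label{eq:weil}
\langle\omega(\bw)\omega(\gamma)\varphi_0,\varphi_0\rangle=M(\gamma)\one_{\cP_\gamma^*}(\bw)\psi(\mathfrak q(\bw)),\qquad |M(\gamma)|=q(\gamma)^{-1/2},
\end{equation}
where $\mathfrak q$ is a quadratic form on $\cP^*_\gamma$ with values in $\Q_p/\Z_p$. Explicitly, let $\gamma=\diag(q_1,q_2,q_2^{-1},q_1^{-1})$, where $q_2\mid q_1$ are powers of $p$. Then $q(\gamma)=q_1q_2$, the lattice $\cP_\gamma^*$ consists of the vectors $(x_1/q_1,x_2/q_2,y_2,y_1)$ with $x_i,y_i\in\Z_p$, and $\mathfrak q$ is a unit multiple of $x_1y_1/q_1+x_2y_2/q_2$.

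\subsection{Representations of the Jacobi group}
Let $\omega_m$ be the Weil representation of $\tilde\cJ(\A)$ in which $\sz(x)$ acts by $\psi(mx)$. Let $\varpi_D$ be induced from the character $\psi_D(n)=\psi(n_{12}+Dn_{23})$ of $\mathsf N(\A)$. By Fourier expansion along $\cH$ and the theta decomposition (see \cite{BS}), the genuine part of $L^2(\cJ(\Q)\backslash\tilde\cJ(\A))$ is a direct integral of components of four types:
\begin{itemize}
\item[(a)] $\omega_m\otimes\tau$, with $m\in\Q^\times$ and $\tau$ a non-trivial constituent of $L^2([\SL_2])$;
\item[(b)] $\varpi_D$ with $D\in\Q^\times$;
\item[(c)] $\omega_m\otimes1$ with $m\in\Q^\times$;
\item[(d)] $\varpi_0$, and the $\cH(\A)$-invariant functions.
\end{itemize}
The \emph{index} of a component is $m$ in case (a) and $D$ in case (b). In case (a), $\tau$ is tempered and lies in the restriction of some $\pi$ as in Hypothesis RL. We then write $\lambda_{2i}(p)$ for the Hecke eigenvalues of $\pi_{2i}$ and put $C(\varpi)=C(\pi_2)C(\pi_4)$. In case (b) we put $C(\varpi)=1$.

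\begin{lemma}\label{lem:norm}
Let $\varpi$ be of type (a) or (b) with index $m$. Let $p\le\infty$ and $g_i=a(t_i)k_i\in\tilde G(\Q_p)$. Let $F$ be a genuine function on $\tilde\cJ(\Q_p)$ with $|F|\le1$, supported on $q(g_1^{-1}jg_2)\le q$. Then $\|\varpi(F)\|\ll|t_1t_2|^{-2}q^{2+\epsilon}$. If $p\notin\Sigma$ and $F$ is invariant under conjugation by $a(\Z_p^\times)$, then
\[
\|\varpi(F)\|\ll(1+\log_pq)^2\,|t_1t_2|^{-2}q^{3/2}\min(q,|t_1t_2/m|)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $h\in\SL_2$ be the reductive part of $j$, let $x$ be its central coordinate, and let $x_1,x_2$ be its other Heisenberg coordinates. By the Cartan decomposition we may take $h=\diag(\rho,\rho^{-1})$ with $|\rho|\ge1$. Up to sign, three of the minors of $a(t_1)^{-1}ja(t_2)$ are $t_1t_2\rho x_1^2$, $t_1t_2\rho^{-1}x_2^2$ and $t_1t_2\rho(x-x_1x_2)$. So on the support of $F$ we have $|\rho|\ll q$, and for each $h$
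\begin{equation}\label{eq:vol}
\mathrm{vol}\{(x_1,x_2)\}\ll q/|t_1t_2|,\qquad \mathrm{vol}\{x\}\ll q/|\rho t_1t_2|,
\end{equation}
the second bound holding for each $(x_1,x_2)$.

In case (a), integrate first over $\cH$. This gives an operator on $\omega_m$. We bound its norm either trivially or by the Hilbert--Schmidt norm, using that $\omega_m$ has formal degree $\asymp|m|$. By \eqref{eq:vol} the norm is
\[
\ll|\rho|^{-1}|t_1t_2|^{-2}q^{3/2}\min(q,|t_1t_2/m|)^{1/2}.
\]
Since $\tau$ is tempered, Herz's majorization (see \cite{CHH}) bounds $\|\varpi(F)\|$ by the integral of this majorant against the Harish-Chandra function of $\SL_2$. That function is $\ll|\rho|^{-1}$ up to a logarithm, and the shell of radius $|\rho|$ has measure $\asymp|\rho|^2$. Both claims follow.

In case (b), $\varpi_D$ is majorized by the tempered representation $L^2(\Q_p^2)$ of $\SL_2$. This gives the bound with $q^2$ in the same way. Let $F_0$ be the integral of $F$ over the center. Plancherel's formula gives $\int_{\Q_p}\|\varpi_{D'}(F)\|_{\rm HS}^2\,dD'\ll\|F_0\|_2^2$, and the integrand is constant on $D\Z_p^{\times2}$. By \eqref{eq:vol}, $\|F_0\|_2^2\ll(1+\log_pq)q^3|t_1t_2|^{-3}$. This gives the other bound.
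\end{proof}

We also use the effective equidistribution of expanding horospheres. There is an absolute $c>0$ such that, for smooth $F$ on $[G]$ of level $N'$ and real $t\ge1$,
\begin{equation}\label{eq:equi}
\int_{[\cJ]}F(ja(t))\,dj=\int_{[G]}F(g)\,dg+O\big(t^{-c}N'^{\,O(1)}\|F\|_{C^{O(1)}}\big),
\end{equation}
with probability measures on both sides. This follows from property (T) by the thickening argument of \cite{KM}, applied to the $\cH$-orbits after truncating the cusp of $[\SL_2]$.

\subsection{Eisenstein series}
Let $f_\nu$, $\nu=(\nu_1,\nu_2)$, be an entire factorizable section of the genuine principal series induced from the Weil character times $|a_1|^{\nu_1}|a_2|^{\nu_2}$. We take it spherical outside $\Sigma$, with Sobolev norms of polynomial growth in vertical strips. For $D\ne0$, the $\psi_D$-coefficient of the Eisenstein series $E(g,f_\nu)$ is a product of local Jacquet integrals $W_{\nu,D,p}$. These converge absolutely on $\re(\nu)=(2\epsilon,\epsilon)$, and hence
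\begin{equation}\label{eq:Wbound}
W_{\nu,D,p}(\diag(a_1,a_2,a_2^{-1},a_1^{-1})k)\ll|a_1|^{2-2\epsilon}|a_2|^{1-\epsilon}.
\end{equation}
For $p\notin\Sigma$, the left side vanishes unless $|a_1/a_2|\le1$ and $|Da_2^2|\le1$. For $p\in\Sigma$, it decays rapidly in these two quantities, with constants polynomial in $|\nu|$.

We use the formula of Bump, Friedberg and Hoffstein \cite{BFH} (see also \cite{Szp}). For the appropriate choice of Weil character, $p\notin\Sigma$ and $v_p(D)\in\{0,1\}$,
\begin{equation}\label{eq:BFH}
W_{\nu,D,p}(1)=\frac{L_p(\frac12+\nu_1,\chi_D)L_p(\frac12+\nu_2,\chi_D)}{\zeta_p(1+2\nu_1)\zeta_p(1+2\nu_2)\zeta_p(1+\nu_1+\nu_2)\zeta_p(1+\nu_1-\nu_2)}.
\end{equation}
Here $\chi_D$ is the character of $\Q(\sqrt D)$. We also use Heath-Brown's bound \cite{HB}, in which $\chi$ runs over primitive real non-principal characters of conductor at most $X$:
\begin{equation}\label{eq:HB}
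\sum_\chi|L(s,\chi)|^4\ll(X|s|)^{1+\epsilon}\qquad(\re(s)\ge1/2).
\end{equation}

Now let $\nu=(\nu_1,\dots,\nu_4)$. Let $\ell$ run over the non-zero linear forms in $\nu$ with coefficients in $\{0,\pm1\}$, and put
\[
\Pi_0=\prod_\ell\ell(\ell-1)(2\ell-1),\qquad\Pi(s)=(s-1)\prod_\ell(s-4-\ell).
\]
Let $H(\nu)=\Pi_0H_1(\nu_1,\nu_2)H_2(\nu_3,\nu_4)$, with $H_1,H_2$ entire and rapidly decreasing in vertical strips. Only finitely many of their seminorms will be used, and these are bounded by $\cC$. Integrating in the region of absolute convergence, define
\[
\Phi(g,g')=\int H(\nu)E(g,f_{\nu_1,\nu_2})\overline{E(g',f_{\bar\nu_3,\bar\nu_4})}\,d\nu,\qquad B(g,g')=\int_{[\cJ]}\Phi(jg,jg')\,dj.
\]
When we multiply an expression linear in $\Phi$ by $\Pi(s)$, we mean that $H$ is multiplied by $\Pi(s)$.

The function $\Phi$ is a finite sum of products $\phi\otimes\overline{\phi'}$ of pseudo-Eisenstein series. These are rapidly decreasing together with their derivatives \cite{MW}. We keep the factor $(2\nu_1-1)(2\nu_2-1)(\nu_1-\nu_2-1)(\nu_1+\nu_2-1)$ in the weight of each $\phi$, and likewise for $\phi'$. We write $\phi_g$ for the function $j\mapsto\phi(jg)$.

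\begin{lemma}\label{lem:Phi}
The following statements hold. Parts (ii) and (iii) also hold for derivatives of $\phi$.
\begin{itemize}
\item[(i)] $\int_{[G]}\Phi(g,g\gamma)\,dg=0$ for all $\gamma$.
\item[(ii)] $\phi_g$ has no component of type (c).
\item[(iii)] For $|t|\ge1$, the part of $\phi_{a(t)k}$ of type (b) has norm $\ll|t|^{-1+\epsilon}$.
\item[(iv)] For $\re(s)<0$, type (d) contributes nothing to $\Pi(s)\int_0^\infty B(a(t)g,a(t)g')t^{s-1}dt$.
\item[(v)] If $\gamma$ is trivial at $\Sigma$, then $\int_{[G]}\phi(g\gamma)\overline{\phi(g)}\,dg\ll\prod_{p\notin\Sigma}\|\gamma\|_p^{-2+\epsilon}$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The Weyl-invariant factor $\prod_{i\le2<j}(\nu_i^2-\nu_j^2)$ of $H$ acts through the centers of the two enveloping algebras. It vanishes on the diagonal, so it annihilates every invariant pairing.

(ii) Unfold the inner product of $\phi_g$ with a theta function of index $m$ along the four orbits of the Borel subgroup on non-zero vectors. For two orbits, the inducing data are invariant under $\sz(x)$, and the integral vanishes. For the other two, the torus in the stabilizer acts on the constant term of the theta function by a character of absolute value $|a|^{1/2}$. Integration over this torus evaluates the weight at $\nu_1=\frac12$ or at $\nu_2=\frac12$, where it vanishes.

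(iii) We may take $t$ real. The squared norm is the sum over $D\ne0$ of the squared norms of the Whittaker coefficients on $\mathsf N(\A)\backslash\cJ(\A)$. Move $\nu$ to $\re(\nu)=(2\epsilon,\epsilon)$. Only $D\ll t^{2+\epsilon}$ with denominator $\ll1$ contribute noticeably. By \eqref{eq:Wbound} and \eqref{eq:BFH}, each of them contributes $\ll t^{-4+\epsilon}|L(\frac12+\nu_1,\chi_D)L(\frac12+\nu_2,\chi_D)|^2$, integrated against a rapidly decreasing weight. Now apply \eqref{eq:HB}.

(iv) The $\cH$-invariant part involves only the constant terms along the Klingen parabolic, and $a(t)$ is central in its Levi subgroup. The $\varpi_0$-part involves only the constant terms along the Siegel parabolic. There we can replace $a(t)$ by the central element $\diag(t^{-1},t^{-1},t,t)$, by a change of variables in $\SL_2$ with Jacobian $t^2$. In both cases, the Harish-Chandra homomorphism shows that $t\partial_t$ acts as $-4+\ell$ for some $\ell$. So $\Pi(s)$, whose coefficients are Weyl-invariant, acts as a multiple of $s+t\partial_t$. Integrate by parts.

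(v) In the inner product formula for pseudo-Eisenstein series, move $\nu$ to $\re(\nu)=(2\epsilon,\epsilon)$. The weight cancels the poles of the intertwining operators. The element $\gamma$ contributes the spherical function with parameter $\nu$, which satisfies the stated bound.
\end{proof}

\section{A delta symbol with square moduli}\label{sec:delta}
This section gives an exact form of the identity from the introduction. It involves a second index $e$, which will appear in Section \ref{sec:fe}.

Let $p\notin\Sigma$. Put $g_0^i(\mu)=1$, and for $j\ge1$ put
\[
g_j^i(\mu)=\begin{cases}p^{j/2}\one_{\mu\ge j}-p^{j/2-1}\one_{\mu\ge j-1},&i\text{ even},\\ p^{(j-1)/2}\one_{\mu=j-1},&i\text{ odd}.\end{cases}
\]
Let $\cW_\mu(y)=\sum_{j\ge0}g_j^j(\mu)y^j$. Let $m=p^\mu m_0$ with $p\nmid m_0$, and let $\chi=(\frac{m_0}p)$; if $m=0$, take $\mu=\infty$ and $\chi=1$. For $l=v_p(e)$, $q=p^{l+j}$ and $d=p^\delta\mid q$, define
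\[
\Gamma_p(q,d;m,e)=g_\delta^\delta(l)\,g_j^{j+\delta}(\mu)\,\chi^{j+\delta},
\]
with the value $0$ if $j<0$. For integers $d\mid q$ and $e$ coprime to $N$, let $\Gamma=\prod_{p\notin\Sigma}\Gamma_p$.

Let $s,v,z\in\C$, and put $z_2=(1-v-z)/2$ and $y=p^{-z_2}$. For a square-free integer $\kappa$, let $\eta$ be the Legendre symbol modulo $p$ of $\kappa p^{-v_p(\kappa)}$. We use the two weights
\begin{align*}
a_p(q,d)&=\one_{q/d=\square}\,(qd)^{-\frac{1+v}2}d^{-\frac12}\Big(\frac{1-p^{-s}}{1-p^{-v-2}}+p^{-s}\one_{d=1}\Big),\\
a_{p,\kappa}(q,d)&=\eta^{v_p(qd)}(qd)^{-z}d^{\frac12}\Big[\frac{1-p^{-s-v-1}}{1-p^{v-1}}\,y^\delta\cW_{v_p(q/d)}(y)+p^{-s-v-1}\one_{d=1}\Big]_\kappa .
\end{align*}
The bracket is regarded as a polynomial in $y$, and only the powers of $y$ with the parity of $v_p(\kappa)$ are kept. Put
\[
F(m,e)=\prod_{p\notin\Sigma}\sum_{d\mid q}a_p(q,d)\Gamma_p(q,d;m,e),
\]
and define $F_\kappa(m,e)$ in the same way from $a_{p,\kappa}$. We write $m\sim\kappa$ if $m\ne0$ and $\kappa m$ is a square in $\Q_p$ for all $p\in\Sigma$.

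\begin{proposition}\label{prop:delta}
For $m\ne0$, $F(m,e)$ is a Dirichlet polynomial in $s$ and $v$. Moreover,
\begin{equation}\label{eq:F0}
F(0,e)=\frac{\zeta^\Sigma(v)}{\zeta^\Sigma(s+v+1)}\,e^{-(1+v)/2}\one_{e=\square}.
\end{equation}
Let $m\sim\kappa$ and $\re(v)<0<\re(s+v)$. Then
\[
\Lambda_\kappa(z)=|me^2|_\Sigma^{(z-1-v)/2}\zeta_\Sigma(z)\zeta^\Sigma(2z)F_\kappa(m,e)
\]
continues meromorphically in $z$ and satisfies $\Lambda_\kappa(z)=\Lambda_\kappa(1-z)$. It is entire unless $\kappa m$ is a square. In that case it has at most simple poles at $z=0,1$, and its residue at $z=1$ is $F(m,e)$.
\end{proposition}
\begin{proof}
Consider the polynomial
\[
\mathcal Z(t,y)=\sum_{j\ge0}\sum_{\delta\le l+j}t^j(\sqrt p\,ty)^\delta g_\delta^\delta(l)g_j^{j+\delta}(\mu)\cW_{l+j-\delta}(y).
\]
With $t=\chi\eta p^{-z}$, the local factor of $F_\kappa$ is
\begin{equation}\label{eq:Fk}
(\eta p^{-z})^l\Big[\frac{1-p^{-s-v-1}}{1-p^{v-1}}\mathcal Z(t,y)+p^{-s-v-1}\mathcal Z(t,0)\Big]_\kappa .
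\end{equation}
The polynomial $\mathcal Z$ is the $p$-part of the twisted Weyl group multiple Dirichlet series of type $A_2$ \cite{BBFH}; see also \cite{CG}. We evaluate it explicitly.

Write $\mathcal Z=(1+t)P^++(1-t^2)P^-$, where $P^+$ contains the powers of $y$ with the parity of $\mu$ and $P^-$ contains the others. Put $U=py^2$, $V=pt^2U$, $\xi=ty^2$ and $[n]_x=1+x+\dots+x^{n-1}$. Then
\[
\cW_{2n}(y)=[n+1]_U-y^2[n]_U+yU^n,\qquad\cW_{2n+1}(y)=(1-y^2)[n+1]_U.
\]
Let $h_n=U^n[n+1]_{V/U}$, and let
\[
S_{a,n}=U^a\sum_{j=0}^a\sum_{i=0}^n(V/U)^jV^i[n+j-i+1]_U.
\]
This is the Schur polynomial $s_{(a+n,a,0)}(1,U,V)$. Put $S_a=S_{a,0}$ and $S_a'=S_a-UVS_{a-1}/p$. Quantities with a negative index are zero. Finally, put
\[
\mathsf c_0=(1-\tfrac Up)(1-\tfrac Vp),\quad\mathsf c_1=1-\xi,\quad\mathsf c_2=\xi(p+p^2\xi-U-V),\quad\mathsf c_3=\mathsf c_1-\mathsf c_0.
\]
Split the sums over $j$ and $\delta$ by parity, and use $[n+1]_U+U[n-1]_U=(1+U)[n]_U$. This gives the following values.

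\smallskip\noindent For $(\mu,l)=(2a,2n)$,
\begin{align*}
U^aP^+&=\mathsf c_1(S_{a,n}+\tfrac{UV}pS_{a-1,n-1})-\mathsf c_2S_{a-1,n}-\mathsf c_3S_{a,n-1},\\
U^aP^-/y&=h_nS'_a-UVh_{n-1}S'_{a-1}.
\end{align*}
For $(\mu,l)=(2a,2n+1)$,
\begin{align*}
U^aP^+&=\frac{\mathsf c_1}{p^2\xi}\big(S_{a+1,n}-(U+V)S_{a,n}\big)+\mathsf c_0S_{a,n}+p\xi\mathsf c_3S_{a-1,n},\\
U^aP^-/y&=p\xi(UV)^ah_n.
\end{align*}
For $(\mu,l)=(2a+1,2n)$,
\begin{align*}
U^{a+1}P^+/y&=h_n(p\mathsf c_3S_a-UV\mathsf c_1S_{a-1})-UVh_{n-1}(\mathsf c_1S_a-\mathsf c_2S_{a-1}),\\
U^aP^-&=S_{a,n}-\tfrac1pS_{a+1,n-1}-\tfrac{UV}pS_{a-1,n}+\tfrac{UV}{p^2}S_{a,n-1}.
\end{align*}
For $(\mu,l)=(2a+1,2n+1)$, we have $P^+=0$ and $U^aP^-=\mathsf c_0S_{a,n}$.
\smallskip

The involution $\iota(t,y)=(1/(pt),\sqrt p\,ty)$ interchanges $U$ and $V$ and fixes $\xi$. So it fixes all the right-hand sides, and
\[
P^+=(\sqrt p\,t)^\mu\,P^+\circ\iota,\qquad P^-=(\sqrt p\,t)^{\mu-1}\,P^-\circ\iota.
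\]
The bracket in \eqref{eq:Fk} selects $P^+$ or $P^-$ according as $\chi_{\kappa m}$ is unramified or ramified at $p$. The factors $1+t$ and $1-t^2$ therefore multiply to $L^\Sigma(z,\chi_{\kappa m})/\zeta^\Sigma(2z)$. For $p\nmid\kappa me$ we have $P^+=1-\chi_{\kappa m}(p)p^{v-1}$, so the remaining product over these primes converges and is independent of $z$. Since $m\sim\kappa$, the local $L$-factors of $\chi_{\kappa m}$ at $\Sigma$ multiply to $\zeta_\Sigma(z)$. The functional equation and the location of the poles now follow from those of $L(z,\chi_{\kappa m})$.

At the pole $z=1$ we have $t=1/p$, $U=p^{1+v}=pV$ and $\xi=p^{v-1}$. The formulas above reduce to $P^+=(1-\xi)\mathsf R$, where in the four cases
\[
\mathsf R=[n]_U+U^n[a+1]_V,\qquad[n+1]_U,\qquad yU^n[a+1]_V,\qquad0.
\]
So the local factor of the residue is
\begin{equation}\label{eq:res}
(\chi/p)^ly^{-\mu-2l}\big((1-p^{-s}/U)\mathsf R+(p^{-s}/U)\one_{2\mid\mu}\big).
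\end{equation}

It remains to compute $F$. Put $x=p^{-(1+v)/2}$. Let $\mathcal F=\sum_{q/d=\square}(qd)^{-(1+v)/2}d^{-1/2}\Gamma_p$, and let $\mathcal F_0$ be the part with $d=1$. Let $\cW^{\rm ev}$ and $\cW^{\rm odd}$ be the even and odd parts of $\cW_\mu(x)$. With $a=\lfloor\mu/2\rfloor$, direct summation gives
\begin{align*}
l=2n:&\quad\mathcal F_0=x^l\cW^{\rm ev},&\mathcal F&=(1-x^2/p)\big([n]_{x^2}\mathcal F_0+x^{2l}[a+1]_{px^2}\big),\\
l=2n+1:&\quad\mathcal F_0=\chi x^l\cW^{\rm odd},&\mathcal F&=(1-x^2/p)[n+1]_{x^2}\mathcal F_0.
\end{align*}
The local factor of $F$ is $(1-p^{-s})\mathcal F/(1-x^2/p)+p^{-s}\mathcal F_0$. It equals $1$ for $p\nmid me$, and $\mu=\infty$ gives \eqref{eq:F0}. Now substitute $x^2=1/U$ and $px^2=1/V$. Up to the common factor $(\chi/p)^ly^{-\mu-2l}$, the quantity $\mathcal F/(1-x^2/p)$ becomes $\mathsf R$, and $\mathcal F_0$ becomes $(1-1/U)\mathsf R+\one_{2\mid\mu}/U$. So the local factor of $F$ equals \eqref{eq:res}.
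\end{proof}

\section{A functional equation for Fourier--Jacobi coefficients}\label{sec:fe}
Let $\Psi(\bw,\gamma)$ be Schwartz in $\bw\in\A^4$, and genuine and compactly supported in $\gamma$. Define
\[
I(\Psi,s)=\int_{[G]}\int_{G(\A)}\Phi(g,g\gamma)\int_{\A^\times/\Q^\times}\sum_{0\ne\bw\in\Q^4}\Psi(t\bw g,\gamma)|t|^s\,d^\times t\,d\gamma\,dg.
\]
Apply Poisson summation in $\bw$. The terms $\bw=0$ disappear by Lemma \ref{lem:Phi}(i). Hence $I(\Psi,s)$ is entire and bounded in vertical strips, and
\begin{equation}\label{eq:FE}
I(\Psi,s)=I(\hat\Psi,4-s),
\end{equation}
where $\hat\Psi$ is the symplectic Fourier transform in $\bw$. For $\re(s)>4$, unfolding gives
\begin{equation}\label{eq:unfold}
I(\Psi,s)=\int_{\cJ(\A)\backslash G(\A)}\int_{G(\A)}\Psi(\be g,g^{-1}g')\int_{\A^\times/\Q^\times}B(a(t)g,a(t)g')|t|^{4-s}\,d^\times t\,dg'\,dg.
\end{equation}

\subsection{The test functions}
Let $p\notin\Sigma$ and let $d\mid q$ be powers of $p$. For $d>1$, let $G_d(b)$ be the number of square roots of $b$ modulo $d$ minus the number modulo $d/p$. Put
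\[
\Psi_p^{q,d}(\bw,\gamma)=\one_{q(\gamma)=q}M(\gamma)\cdot\begin{cases}\one_{\cP_\gamma^*}(\bw),&d=1,\\ \varsigma(q,d)\,\one_{\cP_\gamma^*\setminus p\cP_\gamma^*}(\bw)\,G_d(q\mathfrak q(\bw)),&d>1.\end{cases}
\]
The root of unity $\varsigma(q,d)$ will be chosen in the proof of Lemma \ref{lem:expand}.

For $p\in\Sigma$, take smooth bump functions $\varphi_p$ near $\be$ and $\rho_p$ near the identity, the latter extended to a genuine function. Put
\[
\Psi_p(\bw,\gamma)=\varphi_p(\bw)\int_{\Q_p}\beta_p(x)\rho_p(\sz_\bw(-x)\gamma)\,dx.
\]
Let $\chi_0$ be the product of the indicator functions of $\Z_p$ for $p\mid N$ and of a bump function on $\R$ equal to $1$ near $0$. We specify $\beta=\prod_{p\in\Sigma}\beta_p$ through $\hat\beta(m)=\int\beta(x)\psi(-mx)dx$, and make two choices:
\[
\hat\beta(m)=\chi_0(m)\qquad\text{or}\qquad\hat\beta(m)=\chi_0(m)|m|_\Sigma^\alpha\one_{m\sim\kappa}.
\]
For integers $d\mid q$ coprime to $N$, we call the resulting global test functions $\Psi^{q,d}$ and $\Psi^{q,d}_{\kappa,\alpha}$. To apply \eqref{eq:FE}, we split $\beta$ into dyadic pieces. Their contributions are summable when $\re(\alpha)$ is large.

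\begin{lemma}\label{lem:expand}
There are coefficients $b(m,e;s)$, for $m\in\Z$ and $e\geq1$ coprime to $N$, such that for large $\re(s)$
\begin{align*}
q^{-s}\zeta_d(s)I(\Psi^{q,d},s)&=\zeta^\Sigma(s)\sum_{m,e}b(m,e;s)\Gamma(q,d;m,e),\\
q^{-s}\zeta_d(s)I(\Psi^{q,d}_{\kappa,\alpha},s)&=\zeta^\Sigma(s)\sum_{m\sim\kappa}\sum_e|me^2|_\Sigma^\alpha\,b(m,e;s+2\alpha)\Gamma(q,d;m,e).
\end{align*}
For $r\geq0$, the sum $\sum|b(m,e;s)|(1+|m|e^2)^r$ is $\ll1$ when $\re(s)-2r$ is large.
\end{lemma}
\begin{proof}
The zeta factors restrict $\bw$ to primitive vectors of $\cP_\gamma^*$ at all $p\notin\Sigma$. The factor $q^{-s}$ replaces $\bw$ by $\bw/q$ at these places. In \eqref{eq:unfold}, take $t\in\R_{>0}\times\hat\Z^\times$. Expand $B=\sum_nB_n$, where $B_n(g,\sz(x)g')=\psi(-nx)B_n(g,g')$. We first integrate over $x$ along $\gamma_x=g^{-1}\sz(x)g'$. The places in $\Sigma$ give $\hat\beta(n/t^2)$ times a weight independent of $\beta$.

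Let $p\notin\Sigma$. Call a function Gaussian if it is the product of a constant, the indicator function of a lattice, and $\psi$ of a quadratic form. By the Iwasawa decomposition, $\omega(g)\varphi_0$ is Gaussian. Products and partial integrals of Gaussians are Gaussian. So \eqref{eq:weil}, evaluated at $(\tau\be g,\gamma_x)$, equals
\[
M_0\int_{\Z_p}\psi(y\theta^2+2\tau\lambda\theta)\,d\theta,\qquad y=\lambda^2(x-x_0),
\]
for some $M_0,\lambda,x_0$ depending only on $g,g'$. Put $e=|M_0|^{-2}=p^l$ and $\max(1,|y|)=p^j$. Comparing this Gauss integral with \eqref{eq:weil} gives three facts:
\begin{itemize}
\item $q(\gamma_x)=p^{l+j}$;
\item $\be g/q(\gamma_x)$ is primitive in $\cP^*_{\gamma_x}$ if and only if $|\lambda|=1/e$;
\item for this primitive vector, $\mathfrak q$ is represented by an element of $-y\Z_p^{\times2}$.
\end{itemize}
Hence the integral over $x$ is $M_0e^2\psi(-nx_0/t^2)\one_{|\lambda|=1/e}$ times
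\[
\varsigma(q,d)\int_{\max(1,|y|)=q/e}\Big(\int_{\Z_p}\psi(y\theta^2)d\theta\Big)G_d(-qy)\,\psi\Big(\frac{-ny}{\lambda^2t^2}\Big)dy,
\]
where $\varsigma(q,1)=G_1=1$. This vanishes unless $m=n/e^2$ lies in $\Z_p$. We have $G_d(-qy)=g_\delta^\delta(l)(\frac{-p^jy}p)^\delta$, where the symbol is omitted for even $\delta$. The integral is therefore a Ramanujan sum or a quadratic Gauss sum, according to the parity of $j+\delta$. For even $\delta$ it equals $\Gamma_p(q,d;m,e)$. For odd $\delta$ it differs from $\Gamma_p$ by a root of unity which depends on the parity of $j$. In that case only $l=\delta-1$ contributes, so $j\equiv v_p(q)\pmod2$, and we choose $\varsigma(q,d)$ to cancel this root of unity.

Define $b(m,e;s)$ to be what remains of the integral for $\Psi^{q,d}$, with $n=me^2$ and with $(g,g')$ restricted to the pairs with invariant $e$. It does not depend on $q$ or $d$, and both formulas follow.

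For later use we record the support. Write $g\in\cJ a(t_1)K_p$ and $g'\in\cJ a(t_2)K_p$. Since $q\cP_\gamma^*\subset\cP_\gamma$, we have $|t_1|,|t_2|\le1$. On the ball $|x-x_0|\le e^2$ we have $q(\gamma_x)=e$, and looking at the corner entry gives $|t_1t_2|e^2\le e$. Thus
\begin{equation}\label{eq:supp}
|t_1|_p,|t_2|_p\le1,\qquad|t_1t_2|_p\le p^{-l}.
\end{equation}
The last claim of the lemma follows from this, from the condition $me^2\ll t^2$, and from the rapid decay of $\Phi$.
\end{proof}

\subsection{The dual side}
Let $\sigma=\re(s)<0$. By \eqref{eq:FE} and \eqref{eq:unfold}, the contribution of $\phi\otimes\overline{\phi'}$ to $I(\Psi,s)$ is
\begin{equation}\label{eq:dual}
\int_{\Q^\times\backslash(\A^\times)^2}\int_{K\times K}|t_1t_2|^{s/2}\langle\cT\phi_{g_1},\phi'_{g_2}\rangle\,dk_1\,dk_2\,d^\times t_1\,d^\times t_2,\qquad g_i=a(t_i)k_i.
\end{equation}
On a component $\varpi$, the operator $\cT$ is the tensor product of the operators
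\[
\cT_p=|t_1t_2|^2\int_{\Q_p^\times}|t^2t_1t_2|^{2-s/2}\int_{\cJ(\Q_p)}\hat\Psi_p(t\be g_1,g_1^{-1}jg_2)\varpi(j^{-1})\,dj\,d^\times t.
\]
After multiplication by $\Pi(s)$, only types (a) and (b) contribute, by Lemma \ref{lem:Phi}. For such a $\varpi$, of index $m$, put
\[
n_p=\max(|t_1/t_2|_p,|t_2/t_1|_p),\qquad m_p=|t_1t_2/m|_p.
\]
At a point $(\bw,\gamma)$ we write $T_1=\|\bw\|$ and $T_2=\|\bw\gamma\|$, so that $T_i=|tt_i|$ in the integral above. The operators $\cT_p$ are holomorphic for $\sigma<4$. We estimate them for $-1\le\sigma\le2-\epsilon$.

\begin{lemma}\label{lem:Sigma}
For $p\in\Sigma$ we have $\|\cT_p\|\ll n_p^{\sigma/2-2}$. For $\Psi^{q,d}_{\kappa,\alpha}$ this requires $\re(\alpha)\ge2-\sigma+\epsilon$, and the implied constant is polynomial in $|\alpha|$.
\end{lemma}
\begin{proof}
The part of $\beta_p$ with $x\ll1$ is covered directly by Lemma \ref{lem:norm}. Consider a dyadic piece of $\beta_p$ on $|x|\asymp\Delta$, normalized to be a smooth bump of height $1/\Delta$. Then $q(\gamma)\ll\Delta$ on the support of $\Psi_p$. For fixed $\gamma$, the vector $\bw$ lies within $O(1/\Delta)$ of a line. For fixed $\bw$ and $\gamma$, the variable $x$ lies in a bounded ball. So $\int|\Psi_p|\,d\bw\ll\Delta^{-4}$.

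Let $X_{a,b}$ denote the map $y\mapsto\langle y,a\rangle b$. If $x'=x/(1+x\langle\bw',\bw\rangle)$, then
\[
\sz_{\bw'}(-x')\sz_\bw(x)=1-x'X_{\bw',\bw'-\bw}-xX_{\bw'-\bw,\bw}.
\]
This change of variables shows that $\Psi_p$ is smooth in $\bw$ at scale $1/\Delta$. The same holds in the variable $\bw\gamma$, since $\sz_\bw(-x)\gamma=\gamma\sz_{\bw\gamma}(-x)$. Hence
\[
\hat\Psi_p\ll\Delta^{-4}(1+T_1/\Delta+T_2/\Delta)^{-10}.
\]
By Lemma \ref{lem:norm}, the piece contributes $\ll\Delta^{2-\sigma+\epsilon/2}n_p^{\sigma/2-2}$. Its coefficient in $\beta_p$ is $O(\Delta^{-\re(\alpha)})$ for the second choice of $\beta$, and decays rapidly for the first.
\end{proof}

For $p\notin\Sigma$ we put $\sT_p(q,d)=q^{-2}d^{s-3}\zeta_p(4-s)^{-1}\cT_p$. On the unramified vectors in \eqref{eq:dual}, we have $\sT_p(1,1)=\one_{n_p=1}$.

\begin{lemma}\label{lem:local}
Let $p\notin\Sigma$.
\begin{itemize}
\item[(i)] We have
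\[
\|\sT_p(q,d)\|\ll(1+v_p(q))^2\min(q,m_p)^{1/2}\cdot\begin{cases}n_p^{\sigma/2-2},&d=1,\\\one_{n_p=1},&d=p,\\d^{(\sigma-3)/4}\min(1,d/n_p)^{1-\sigma/2},&p^2\mid d.\end{cases}
\]
\item[(ii)] We have $\|\sT_p(p,p)\|\ll p^{-1/2}$.
\item[(iii)] If $\varpi$ is of type (a) and $m_p=n_p=1$, then the $\sT_p(q,d)$ are scalars, $\sT_p(p,p)\ll p^{-3/2}$, and
\[
\sT_p(p^i,1)=\chi_m(p)^i\lambda_{2i}(p)+O(p^{-1/2})\qquad(i=1,2).
\]
\end{itemize}
\end{lemma}
\begin{proof}
(i) For $d=1$ we have $\hat\Psi_p=qM(\gamma)\one_{\cP_\gamma}$. This has size $q^{1/2}$ and is supported on $T_1,T_2\le1$.

For $d=p^\delta>1$, take $\gamma$ diagonal and write the dual vector as $(y_1^*,y_2^*,q_2x_2^*,q_1x_1^*)$. Then
\[
T_1=\max_i(|y_i^*|,|x_i^*|/q_i),\qquad T_2=\max_i(|x_i^*|,|y_i^*|/q_i).
\]
If $d=p$, only $q_2=1$ occurs, and we need the transform of the Legendre symbol of $x_1y_1$. So $|\hat\Psi_p|\le q^{1/2}/p$, and the support has $T_1=T_2=p$.

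Let $p^2\mid d$, and ignore primitivity at first. Up to a root of unity, $G_d(b)=d^{-1/2}\sum_a(\frac ap)^\delta\psi(ab/d)$, where $a$ runs over the units modulo $d$. Put $d_1=\max(1,d/q_2)$ and $d_2=\max(1,d/q_1)$, so that $d_i\le q_i$ and $d_1d_2\le d$. The transform of the term $a$ is supported on $|x_i^*|,|y_i^*|\le d_i$. There it equals $q(d_1d_2)^{-1}\psi(ca^{-1}b^*)$, where $c$ is a fixed unit and $b^*=d_1x_1^*y_1^*+d_2x_2^*y_2^*$. If $T_1T_2>d_1d_2$, then $|b^*|\geq T_1T_2/d_1>d_2$. In that case the sum over $a$ vanishes unless $|b^*|=p$, and then it saves a factor $p^{1/2}$. Altogether,
\[
\hat\Psi_p\ll q^{1/2}(pd)^{1/2}(T_1T_2)^{-1},\qquad\text{with support in }T_1,T_2\le d,\ T_1T_2\le pd.
\]
The imprimitive vectors obey the same bound, because $G_{p^2}(p^2b)=p-1$, and $G_d(p^2b)=pG_{d/p^2}(b)$ for $p^3\mid d$. In all three cases, (i) now follows from Lemma \ref{lem:norm} by summing over $t$. In the last case we use $pd\le d^{3/2}$.

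(ii) We may take $t_1=t_2=1$. The computation above shows that $\hat\Psi_p^{p,p}=\pm\Psi_p^{p,p}$. This confines $j$ to $\sz(p^{-1}\Z_p^\times)\cJ(\Z_p)$, where the Legendre symbols in $M$ and $G_p$ cancel. So $\sT_p(p,p)$ is $O(p^{-3/2})$ times the Ramanujan sum modulo $p$ of the central character of $\varpi$. This proves (ii) and the bound for $\sT_p(p,p)$ in (iii).

(iii) The $\cJ(\Z_p)$-fixed vectors in $\omega_m\otimes\tau$ form a line. Thus $\sT_p(q,1)$ is $1/q$ times the integral, over $q(j)=q$, of $M(j)$ against the conjugate spherical matrix coefficients of $\omega_m$ and $\tau$. We use the notation of \eqref{eq:vol}.

The part with $|\rho|=q=p^i$ is a single double coset, of volume $q^3(1+1/p)$. On it, the two Weil coefficients multiply to $\chi_m(p)^i/q$. By Macdonald's formula, the coefficient of $\tau$ is $(\lambda_{2i}(p)-\lambda_{2i-2}(p)/p)/(q(1+1/p))$, with $\lambda_0=1$. This gives the main term.

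For $|\rho|<q$, the coefficient of $\omega_m$ has size $|\rho|^{-1/2}$ and is supported on a set of $(x_1,x_2)$ of measure $|\rho|$. By \eqref{eq:vol}, this part contributes $\ll(|\rho|/q)^{1/2}$.
\end{proof}

\subsection{The terms with $m=0$}
For each $p\mid N$, fix a coset of $\Z_p^{\times2}$ of valuation $0$ or $1$. Let $\mathcal D$ be the set of integers which lie in all these cosets. Put $w=(s-\nu_1-\dots-\nu_4)/2$.

\begin{lemma}\label{lem:zero}
Given $Y\geq2$, we can choose $f_\nu$, $\varphi_p$ and $\rho_p$, with levels and Sobolev norms $(NY)^{O(1)}$, so that
\[
\sum_{e=\square}\frac{b(0,e;s)}{e^{(1+v)/2}}=\int_{\re(\nu)=\epsilon(2,1,2,1)}H(\nu)\sum_{D\in\mathcal D}\frac{\Omega(\mathrm{sgn}\,D,\nu,s)}{|D|^w}\prod_{p\notin\Sigma}C_p(D,\nu,v)\,d\nu.
\]
The function $\Omega$ is holomorphic for $\re(s)>1$, and $\Omega=\one_{D>0}+O((|s|+|\nu|)^{O(1)}/Y)$ in vertical strips, uniformly in $N$ and $Y$. The factor $C_p$ does not depend on $N$ or $Y$. If $p^2\nmid D$, it is the product of \eqref{eq:BFH} for $(\nu_1,\nu_2)$ and for $(\nu_3,\nu_4)$. In general $C_p\ll|D|_p^{-1/3}$ for $\re(v)\ge9/10$. In particular, the right side converges absolutely for $\re(s)>2$ and $\re(v)\ge9/10$, if $\epsilon$ is small enough.
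\end{lemma}
\begin{proof}
A component $\varpi_D$ of type (b) contributes to $B$ the inner product of two Whittaker functions over $\mathsf N(\A)\backslash\cJ(\A)$. This factors into local integrals.

Let $p\in\Sigma$. Start with a section supported on the big cell and given by a Schwartz function on $\mathsf N$. On the torus, its Whittaker function is the Weil character times $|a_1|^{2-\nu_1}|a_2|^{1-\nu_2}\varrho(a_1/a_2,Da_2^2)$, where $\varrho$ is a test function of our choice. Convolving the section along $\cH$ multiplies $W_{\nu,D,p}(ha(t))$ by a test function of our choice, evaluated at the bottom row of $h\in\SL_2$ divided by $t$. We use it to localize this vector near $(0,1)$. Finally we take $\varphi_p$ and $\rho_p$ with much smaller supports.

For finite $p$, let $\varrho(1,\cdot)$ be the indicator function of the chosen coset. After normalization, the local integral is exactly that indicator function. At $p=2$ these choices also annihilate the components of type (d), because the smaller Bruhat cells do not meet the support of the section.

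For $p=\infty$, let $\varrho(1,\cdot)$ be supported within $1/Y$ of $1$, and localize the other variables at scales $Y^{-O(1)}$. The integral over $t$ is homogeneous of degree $-w$ in $D$. By \eqref{eq:Wbound}, applied to derivatives, it is approximated by a constant times $\int_0^\infty|\varrho(1,D/t^2)|^2t^{-2w-1}dt$. After normalization, this gives $\Omega$.

Let $p\notin\Sigma$. In the definition of $b(0,e;s)$ we may use $q=e$ and $d=1$. The local test function then has size $e^{-1/2}$, and it is supported on $q(\gamma)=e$ and on \eqref{eq:supp}. By \eqref{eq:Wbound}, the local vector at height $t_i$ vanishes unless $|D|\le|t_i|^2$, and its norm is $\ll|t_i|^{-2}|D|^{-\epsilon}$. If $p^2\nmid D$, this forces $|t_1|=|t_2|=e=1$, and only the values \eqref{eq:BFH} remain. In general we have $e\le1/|D|$, and Lemma \ref{lem:norm} bounds each term by
\[
e^{(1-\re(v))/2}\min\big(e,(e|D|)^{-1}\big)^{1/2}|D|^{-\epsilon}\ll|D|^{-3/10-\epsilon}.
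\]
There are $(1+v_p(D))^{O(1)}$ terms. The convergence now follows from \eqref{eq:HB}.
\end{proof}

\section{The main estimate}\label{sec:estimate}
We keep the test data of Lemma \ref{lem:zero}.

\begin{proposition}\label{prop:main}
There is an absolute constant $\eta_1>0$ such that
\[
\mathcal B(s)=\Pi(s)\Pi(s+1)\Pi(s+2)\sum_{e=\square}\frac{b(0,e;s)}e
\]
continues holomorphically to $\re(s)\geq2-\eta_1$. For $2-\eta_1\le\re(s)\le3$, it is $\ll(\cC|s|)^{O(1)}$.
\end{proposition}

Put $\Xi(s)=\zeta^\Sigma(s)\Pi(s)$, which is entire. Let $h(s)=e^{(s-i\tau_0)^2}$ with $\tau_0$ real and $|\tau_0|\le\cC$. Let $Q\geq1$ and $R=Q^{2/3+\eta_0}$, with $\eta_0>0$ to be chosen. Integrating over vertical lines far to the right, define
\[
\cI=\iint h(s)e^{v^2}Q^sR^v\,\Xi(s)\Xi(s+v)\Xi(s+v+1)\sum_{m,e}b(m,e;s)F(m,e)\,ds\,dv.
\]
Write $\cI=\cI_0+\cI_1$, according as $m=0$ or $m\ne0$. We will show that both $\cI$ and $\cI_1$ are smaller than $Q^2R$ by a power of $Q$.

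All integrands below decay like Gaussians in the imaginary parts. When we specify a contour, it is understood to be displaced by $O(\epsilon)$ into the region of convergence.

\subsection{Summing over the dual side}\label{sec:sum}
If $\varpi$ occurs in both $\phi_{g_1}$ and $\phi'_{g_2}$, then $m_p\ge n_p$ for all $p\notin\Sigma$. We call $p$ \emph{good} if $m_p=1$, and we put $\mathsf m=\prod_{p\notin\Sigma}m_p$.

\begin{lemma}\label{lem:sum}
Suppose that an operator $\cT$ has norm $\ll C(\varpi)^\epsilon\mathsf m^{\vartheta+\epsilon}\theta(t_2/t_1)$ on each component $\varpi$, where $\vartheta\geq0$ and $\int_{\A^\times}\theta\ll1$. Then type (a) contributes $O(1)$ to \eqref{eq:dual} if $\sigma<-2\vartheta$, and type (b) contributes $O(1)$ if $\sigma<2-2\vartheta$.
\end{lemma}
\begin{proof}
By the product formula, $\mathsf m=|t_1t_2|\,|m/t_1^2|_\Sigma^{1/2}|m/t_2^2|_\Sigma^{1/2}$. The last two factors are absorbed by the levels and derivatives of $\phi$ and $\phi'$.

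Choose the representative $t_1\in\R_{>0}\times\hat\Z^\times$. Then the level of $\tau$ is polynomial in $\cC$ and $|m|$. Its Casimir eigenvalue, multiplied by $m/t_1^2$, is the eigenvalue of a fixed differential operator applied to $\phi$. So $C(\varpi)^\epsilon$ costs $(1+|t_1|)^{O(\epsilon)}$ and finitely many derivatives.

By Cauchy--Schwarz, it remains to bound $\int_0^\infty t^{\sigma+2\vartheta+\epsilon}\|\phi_{a(t)k}\|^2\,dt/t$. The norm is bounded, and it decays rapidly as $t\to0$. For type (b) we use Lemma \ref{lem:Phi}(iii) as well.
\end{proof}

After summing over $q$ and $d$, the local operator at $p\notin\Sigma$ will have the form $\sum_{d\mid q}A_p(q,d)\sT_p(q,d)$. We say that the weights $A_p$ \emph{have exponent $\vartheta$} if
\[
\sum_{d\mid q}|A_p(q,d)|\,\|\sT_p(q,d)\|\ll m_p^\vartheta\,\theta_p(n_p),\qquad\theta_p(1)=1,\quad\sum_{i\ge1}\theta_p(p^i)\ll p^{-1-c},
\]
for some $c>0$. In that case, by Lemma \ref{lem:Sigma}, the places in $\Sigma$ and the primes that are not good contribute a factor $\mathsf m^{\vartheta+\epsilon}\theta(t_2/t_1)$ as in Lemma \ref{lem:sum}. Only the product over the good primes then remains to be bounded.

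\subsection{The full sum}
\begin{lemma}\label{lem:first}
There is an absolute $c_0\in(0,1/10]$ such that
\[
\cI\ll Q^\epsilon\big(Q^{-3/10}R^{22/5}+Q^{c_0}R^{4-2c_0}\big).
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:expand},
\[
\Xi(s)\sum_{m,e}b(m,e;s)F(m,e)=\Pi(s)\sum_{d\mid q}\Big(\prod_{p\notin\Sigma}a_p(q_p,d_p)\Big)q^{-s}\zeta_d(s)I(\Psi^{q,d},s),
\]
where $q_p,d_p$ are the $p$-parts of $q,d$. The factors $1-p^{-s}$ in $a_p$ cancel $\zeta_d(s)$. Substitute $v=2u+3-2s$. Keeping $\re(u)$ large, move $s$ to $\sigma<0$ term by term, and insert \eqref{eq:dual}. The resulting weights $A_p$ are supported on $q/d=\square$. On all the contours below they satisfy
\[
A_p(q,d)=(qd)^{-u}d^{1/2}(1+O(p^{-2})).
\]

Let $\sigma\le1/10$, and apply Lemma \ref{lem:local} with $\min(q,m_p)^{1/2}\le q^{1/2-\vartheta}m_p^\vartheta$. The weights have exponent $O(\epsilon)$ for $\re(u)\ge1/2-\epsilon$, and exponent $3/20$ for $\re(u)\ge2/5$. Indeed, in the second case $|A_p|q^{7/20}\ll q^{-1/20}d^{1/10}$. This suffices except at $q=d=p$, where we use part (ii) of the lemma.

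For type (b), take $\re(u)=1/2$ and $\sigma=c_0$. Each good prime contributes $1+O(p^{-1-\epsilon})$. By Lemma \ref{lem:sum}, the contribution is $\ll Q^{c_0+\epsilon}R^{4-2c_0}$.

For type (a) and $\re(u)\ge2/5$, a good prime contributes $1+\lambda_4(p)p^{-2u}+O(p^{-11/10})$. Choose $t_1\in\R_{>0}\times\hat\Z^\times$, and put
\[
\mathcal L(u)=\prod_{p\notin\Sigma,\ p\nmid m}(1+\lambda(p)p^{-2u}),\qquad\lambda(p)=\lambda_4(p)-\lambda_2(p)/p.
\]
Since $p>100$, none of the factors vanishes. The product over the good primes, the function $\mathcal L(u)$ and the function $L(2u,\pi_4)$ differ by holomorphic factors of size $\mathsf m^{\epsilon}$. For each $\varpi$ separately, take $\sigma=-3/10$ and move $u$ to $\re(u)=2/5$. By Hypothesis RL and Lemma \ref{lem:sum}, the new contour contributes $\ll Q^{-3/10+\epsilon}R^{22/5}$.

We may have crossed up to five poles $u_j$ on $\re(u)=1/2$, counted with multiplicity. We show that their residues are small on average. For $L\ge1$ and $0\le i\le4$, let $\mathsf r_i(\varpi)$ be the sum of the residues of
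\[
u^i\mathcal L(u)e^{(u-i\tau_0)^2/2}L^{2u-1}.
\]
Apart from the factor $Q^sR^{4-2s}$, our integrand is the case $i=0$ of this function, multiplied by an operator-valued function $\mathcal G(u)$. On $|\re(u)-1/2|\le\epsilon$, the function $\mathcal G$ is holomorphic, has Gaussian decay, and is $\ll(QL\mathsf m)^{O(\epsilon)}\theta(t_2/t_1)$. The residues do not change if we replace $\mathcal G$ by its Hermite interpolation polynomial
\[
\frac1{2\pi i}\oint\mathcal G(u')\frac{\mathsf Q(u')-\mathsf Q(u)}{\mathsf Q(u')(u'-u)}\,du',\qquad\mathsf Q(u)=\prod_j(u-u_j),
\]
where we integrate over the two edges of the strip. The coefficients of this polynomial obey the same bound, uniformly in the $u_j$. So it is enough to estimate the $\mathsf r_i$.

By Hypothesis RL,
\[
\mathsf r_i(\varpi)=\frac1L\sum_r\lambda(r)V_i(r/L)+O\big((C(\varpi)\mathsf m)^\epsilon L^{-1/5}\big).
\]
Here $\lambda(r)$ are the Dirichlet coefficients of $\mathcal L$, and $V_i$ decays rapidly and does not depend on $\varpi$. For square-free $r$ coprime to $N$, let $\mathsf U_r=\prod_{p\mid r}\mathsf U_p$, where
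\[
\mathsf U_p=p^{-2}\int_{\cJ(\Z_p)\diag(1,p^2,p^{-2},1)\cJ(\Z_p)}M(j)\,j^{-1}dj\cdot\Big(1-\int_{\Z_p}\sz(x/p)\,dx\Big).
\]
By the proof of Lemma \ref{lem:local}(iii), $\mathsf U_r$ acts by $\lambda(r)\ll r^\epsilon$ on the components of $\phi_{g_1}$ of type (a). For $r>1$ it annihilates the other components.

Expand $\|L^{-1}\sum_rV_i(r/L)\mathsf U_r\phi_{g_1}\|^2$ as a sum over $r,r'$. The pairs with $(r,r')>L^{1/10}$ contribute $\ll L^{-1/10+\epsilon}$. For the other pairs we apply \eqref{eq:equi} and Lemma \ref{lem:Phi}(v). Since $\mathsf U_p$ has mass $\ll p^3$ and is supported on $\|j\|_p\ge p^2$, we get
\[
\langle\mathsf U_r\phi_{g_1},\mathsf U_{r'}\phi_{g_1}\rangle\ll(r,r')^8(rr')^{-1+\epsilon}+(rr')^{O(1)}|t_1|^{-c}\qquad(|t_1|\ge1).
\]
Take $L$ to be a small power of $\max(1,|t_1|)$. Then multiplying the components of $\phi_{g_1}$ by $\mathsf r_i(\varpi)$ gives a vector of norm $\ll(1+|t_1|)^{-2c_0}$, for some absolute $c_0>0$. The same holds for derivatives of $\phi$.

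We may take $c_0$ so small that $\theta(n)|n|^{c_0/2}$ is still integrable. In the residual terms we can then move $s$ to $\sigma=c_0$, and the integral over $t_1,t_2$ still converges. These terms contribute $\ll Q^{c_0+\epsilon}R^{4-2c_0}$.
\end{proof}

\subsection{The terms with $m\ne0$}
\begin{lemma}\label{lem:second}
We have $\cI_1\ll Q^\epsilon(Q^5R^{-7/2}+Q^4R^{-2})$.
\end{lemma}
\begin{proof}
Move $v$ far to the left, keeping $\re(s+v)$ large. The function
\[
\mathcal K(z)=(2z-1)e^{z(z-1)}\,\Xi(s+v+1-z)\,\Xi(s+v+z)
\]
is odd under $z\mapsto1-z$. For each $m\neq0$, exactly one square-free $\kappa$ makes $\kappa m$ a square. So Proposition \ref{prop:delta} gives
\[
\Xi(s+v)\Xi(s+v+1)F(m,e)=\sum_{\kappa:\ m\sim\kappa}\frac1{2\pi i}\int_{(2)}\Lambda_\kappa(z)\mathcal K(z)\,dz.
\]
Move $z$ further to the right, keeping $\re(z_2)$ large. Put $\alpha=(z-1-v)/2$ and $s'=s-2\alpha=s+v+1-z$. By Lemma \ref{lem:expand}, $\cI_1$ is the integral of
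\[
Q^sR^v\,\Pi(s')\sum_\kappa\sum_{d\mid q}\Big(\prod_{p\notin\Sigma}a_{p,\kappa}(q_p,d_p)\Big)q^{-s'}\zeta_d(s')I(\Psi^{q,d}_{\kappa,\alpha},s')
\]
against a function of Gaussian decay which is holomorphic for $\re(z)>1/2$.

While $\re(s')$ is still large, we truncate the series $\zeta_d(s')=\sum_{n\mid d^\infty}n^{-s'}$ at a fixed large power of $Q$, with a negligible error. The truncated series is entire, and it is $\ll(dQ)^{O(\epsilon)}$ for $\re(s')\geq-\epsilon$. The exponent of $d$ here may be taken as small as we like.

Use $s'$, $u=z+s'-2$ and $z_2$ as coordinates. Then
\[
s=2u+2z_2+2-s',\qquad v=s'-1-u-2z_2,\qquad\alpha=u+z_2+1-s'.
\]
Move $s'$ to the left of the imaginary axis term by term, and insert \eqref{eq:dual}. For a component $\varpi$ of type (a) and index $m$, call $\kappa$ \emph{polar} if $L(u,\pi_2\otimes\chi_{\kappa m})$ has a pole. Since $\pi_2$ has at most three isobaric constituents, there are at most three polar $\kappa$ for each $\varpi$. We choose the contours as follows.
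\[
\begin{array}{l|c|c}
&\re(s',u,z_2)&\re(s,v)\\\hline
\text{type (a), $\kappa$ not polar}&(0,\frac12,1)&(5,-\frac72)\\
\text{type (a), $\kappa$ polar}&(0,1,0)&(4,-2)\\
\text{type (b)}&(2,1,1)&(4,-2)
\end{array}
\]
No poles are crossed. We have $\re(u+z_2)>1$ throughout, so Lemma \ref{lem:Sigma} applies. It remains to check the hypothesis of Lemma \ref{lem:sum} with $\vartheta=0$.

The weights are $A_p(q,d)=a_{p,\kappa}(q,d)q^{2-s'}d^{3-s'}$. We have $\cW_n(y)\ll(n+1)\max(1,\sqrt p\,|y|)^n$ for $|y|\le1$. So on all three contours
\[
A_p(q,d)\ll q^{-1/2-\epsilon},
\]
and on the third one even $A_p(q,d)\ll q^{-1-\epsilon}d^{-1/2}$. By Lemma \ref{lem:local}, the weights have exponent $0$.

At a good prime, the terms with $p^2\mid q$ and the term $q=d=p$ contribute $O(p^{-1-\epsilon})$ in total. If $p\nmid\kappa$, the remaining weights are
\[
A_p(1,1)=1+O(p^{-2}),\qquad A_p(p,1)=\chi_\kappa(p)p^{-u}(1-y^2+O(p^{-2})).
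\]
If $p\mid\kappa$, they are $A_p(1,1)\ll|y|$ and $A_p(p,1)=0$.

On the third contour, the sum over $\kappa$ and the product over the good primes therefore converge absolutely. On the second contour, the product converges absolutely for each of the at most three values of $\kappa$.

On the first contour, fix $\kappa$ and $d$. By Lemma \ref{lem:local}(iii), the product over the good primes $p\nmid\kappa d$ is $L(u,\pi_2\otimes\chi_{\kappa m})$ times a factor $\ll(\kappa d\mathsf m)^{\epsilon'}$, for any $\epsilon'>0$. By Hypothesis RL, it is $\ll(C(\varpi)|\kappa|d\mathsf m)^{\epsilon'}$. Each good prime dividing $\kappa d$ contributes $O(p^{-1-\epsilon})$. So the sum over $\kappa$ and $d$ converges if $\epsilon'$ is small enough.

Lemma \ref{lem:sum} now applies on each contour, and the last column of the table gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
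Take $\eta_0=c_0/20$. Divided by $Q^2R$, the four terms in Lemmas \ref{lem:first} and \ref{lem:second} are at most $Q^\epsilon$ times
\[
Q^{-1/30+17\eta_0/5},\qquad Q^{-c_0/3+3\eta_0},\qquad Q^{-9\eta_0/2},\qquad Q^{-3\eta_0}.
\]
Hence $\cI_0=\cI-\cI_1\ll Q^{2-2\eta_0}R$.

On the other hand, insert \eqref{eq:F0} into $\cI_0$. By Lemma \ref{lem:zero}, we can move the contours to $\re(s)=2+\epsilon$ and $\re(v)=9/10$. The new integral is $\ll Q^{2+\epsilon}R^{9/10}$, and we cross the pole of $\zeta^\Sigma(v)$. Comparing the two estimates gives
\[
\int_{(3)}h(s)\zeta^\Sigma(s)\zeta^\Sigma(s+1)\mathcal B(s)Q^s\,ds\ll Q^{2-2\eta_0}\qquad(Q\ge1).
\]
For $Q\le1$ the left side is $\ll Q^3$. Take the Mellin transform in $Q$. The proposition follows with $\eta_1=\eta_0$, on choosing $\tau_0=\im(s)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
Let $\re(s_j)>2$ for $j>4$. Recall that $w=(s-\nu_1-\dots-\nu_4)/2$, and put
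\[
\mathcal A(\nu,s)=2^{-w}A(\tfrac12+\nu_1,\dots,\tfrac12+\nu_4,s_5,\dots,s_k,w).
\]
In these coordinates, the barrier $\re(s_1+\dots+s_4+2w)=4$ lies on $\re(s)=2$. Let
\[
\mathcal Q(\nu,s)=\nu_1\nu_2\nu_3\nu_4(\nu_1^2-\nu_2^2)(\nu_3^2-\nu_4^2)\,\Pi_0\,\Pi(s)\Pi(s+1)\Pi(s+2).
\]
The factor $\Pi(s+2)$ vanishes on $w=w_J$ for every $J\subset\{1,2,3,4\}$. By Theorem \ref{thm:cech}, $\mathcal Q\mathcal A$ is therefore holomorphic and polynomially bounded for $\re(s)>2$ and $|\re(\nu_i)|\le1/100$.

Let $|\re(\nu^0_i)|<1/1000$ and $Y\geq2$. We approximate $\mathcal Q\mathcal A(\nu^0,s)$ on $2+\epsilon\le\re(s)\le3$ by functions to which Proposition \ref{prop:main} applies. The errors below are polynomial in $|s|$ and $|\nu^0|$, and $c>0$ denotes a constant independent of $\epsilon$.

First put
\[
K_Y(\nu)=\prod_{j=1}^4e^{\nu_j^2}\,\frac{Y^{\nu_j}-Y^{-\nu_j}}{2\pi i\,\nu_j}.
\]
Shifting each variable to the left and to the right gives
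\[
\mathcal Q\mathcal A(\nu^0,s)=\int K_Y(\nu-\nu^0)\,\mathcal Q\mathcal A(\nu,s)\,d\nu+O(Y^{-c}).
\]
We take the integral over the contour of Lemma \ref{lem:zero}. There the Dirichlet series of $\mathcal A$ converges absolutely, and $K_Y(\nu-\nu^0)$ has mass $\ll Y^{1/100}$. We write the series as a sum over positive even square-free integers $D=2d$.

Second, expand $\prod_{j>4}L(s_j,\chi_D)$ as a sum over $n$ and discard the terms with $n>Y$. This costs $O(Y^{-c})$.

Third, use \eqref{eq:BFH} to write the remaining four $L$-functions as a product of eight zeta functions and of the local factors $C_p(D,\nu,1)$. At the primes $p<100$ and $p\mid n$, we keep the condition $p^2\nmid D$ and use the explicit quotient in \eqref{eq:BFH}. At the other primes, we detect square-freeness by $\sum_{a^2\mid D}\mu(a)$. By \eqref{eq:HB} and the bound $C_p\ll|D|_p^{-1/3}$, the terms with $a>Y$ contribute $O(Y^{-c})$. Replacing $\one_{D>0}$ by $\Omega$ also costs $O(Y^{-c})$.

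Call the resulting function $\mathcal A_Y(\nu^0,s)$. For square-free $a\le Y$ we have
\[
\one_{a^2\mid D}=\sum_{a_1\mid a}\mu(a_1)\prod_{p\mid a_1}\one_{p^2\nmid D}.
\]
Let $N$ be the product of the primes which divide $a_1n$ or are less than $100$. Split the sum over $D$ according to the cosets of $\Z_p^{\times2}$ for $p\mid N$. On each piece, $\chi_D(n)$ is constant, and the local factors at $p\mid N$ are polynomials in the $p^{\pm\nu_j}$. We absorb these polynomials, the zeta functions and $K_Y$ into $H_1$ and $H_2$. The first factors of $\mathcal Q$ cancel the poles of the zeta functions.

Thus $\mathcal A_Y$ is a sum of $Y^{O(1)}$ functions $\mathcal B(s)$, each with $\cC\ll(Y+|\nu^0|)^{O(1)}$. By Proposition \ref{prop:main}, $\mathcal A_Y$ is holomorphic for $\re(s)\ge2-\eta_1$, and
\[
\mathcal A_{2Y}-\mathcal A_Y\ll\begin{cases}Y^{O(1)},&\re(s)=2-\eta_1,\\Y^{-c},&\re(s)=2+\epsilon.\end{cases}
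\]
By the Phragm\'en--Lindel\"of principle, the telescoping sum over $Y=2^i$ converges for $\re(s)>2-\eta_2$, with some $\eta_2>0$. This continues $\mathcal Q\mathcal A$ to that region, holomorphically in all variables and with polynomial bounds.

The polynomial $\mathcal Q$ is a product of linear factors. If one of them vanishes somewhere in the new tube, then its zero set there is connected and meets $\re(s)>2$, where Theorem \ref{thm:cech} describes the poles of $A$. So dividing by $\mathcal Q$ creates no poles other than $w=w_J$. We have therefore continued $A\prod_J(w-w_J)$ to a tube neighborhood of the point $(\frac12,\frac12,\frac12,\frac12,3,\dots,3,1)$, which lies on our barrier.

By Bochner's tube theorem, the function extends to the convex hull of this neighborhood and $\mathcal R_k$. The polynomial bounds extend with it, as explained in \cite{Cec}. The convex hull contains a neighborhood of the relative interior of the barrier. The other barriers are obtained by permuting the $s_j$ and by applying the functional equations of the $L(s_j,\chi_{8d})$. \qed

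\section{Proof of the corollaries}
\begin{proof}[Proof of Corollary \ref{cor:fourth}]
By Theorem \ref{thm:main}, there is a $\delta_0>0$ such that $A\prod_J(w-w_J)$ is holomorphic and polynomially bounded for $\re(w)\ge1-\delta_0$ and $|\re(s_j)-\frac12|\le\delta_0/10$. Move the contour in \eqref{eq:perron} to $\re(w)=1-\delta_0$. We cross all sixteen poles $w_J$, and their residues give the sum in \eqref{eq:recipe}. The remaining integral is $\ll X^{1-\delta_0}\prod_j(1+|s_j|)^{O(1)}$. This proves the corollary for small enough $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:swap}]
Take $\re(w)=2-2\sigma$. The inequalities \eqref{eq:region} with $t\le3$ hold strictly, because $\sigma<3/4$. Those with $t=4$ hold strictly unless the indices are $1,2,3,4$. Reflecting an inequality in a variable $s_j$ that does not occur in it adds $2\re(s_j)-1>0$ to the difference between its two sides. Reflecting in a variable that does occur leaves it unchanged. So our point lies in the relative interior of a barrier.

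By Theorem \ref{thm:main}, we can move the contour in \eqref{eq:perron} to $\re(w)=2-2\sigma-\delta$, for a small $\delta>0$ chosen so that this line contains no pole. The poles that we cross give the corresponding terms of \eqref{eq:recipe}. The other terms and the shifted integral are $O(X^{2-2\sigma-\delta})$.
\end{proof}

\end{document}
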